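\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Tc}{\mathcal T}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Uniqueness of the vortex among all critical points]
{On Brezis' Open Problem 2.1 in dimensions $n\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq3$ and every $\varepsilon>0$, the radial vortex is the only solution of the Ginzburg--Landau system in the unit ball of $\R^n$ with boundary value $u(x)=x$. In these dimensions uniqueness was known among minimizers. The proof uses a Pohozaev identity centered at a zero of the solution. An explicit comparison function shows that every zero lies within distance $1/\sqrt6$ of the origin. We then divide the solution, on each ray issuing from the zero, by the radial profile of the ball whose radius is the length of that ray. This forces the zero to be the origin and the solution to be radial.
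\end{abstract}

\maketitle

\section{Introduction}

The Ginzburg--Landau energy without magnetic field is the basic model for vortices; see the books \cite{BBH,PR}. On the unit ball $B_1\subset\R^n$, for maps with values in $\R^n$, it reads
\[
 E_\varepsilon(u)=\frac12\int_{B_1}|\nabla u|^2\dd x
 +\frac1{4\varepsilon^2}\int_{B_1}(1-|u|^2)^2\dd x .
\]
We consider its critical points with the simplest boundary value of degree one:
\begin{equation}\label{GL}
 \begin{cases}
 -\Delta u=\varepsilon^{-2}(1-|u|^2)u&\text{in }B_1,\\
 u(x)=x&\text{on }\partial B_1.
 \end{cases}
\end{equation}
One solution is the radial vortex $U_\varepsilon(x)=f_\varepsilon(|x|)x/|x|$, where
\begin{equation}\label{ODE}
 -f_\varepsilon''-\frac{n-1}rf_\varepsilon'+\frac{n-1}{r^2}f_\varepsilon
 =\frac{(1-f_\varepsilon^2)f_\varepsilon}{\varepsilon^2},
 \qquad f_\varepsilon(0)=0,\quad f_\varepsilon(1)=1.
\end{equation}
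This problem has exactly one positive solution, and $0<f_\varepsilon<1$, $f_\varepsilon'>0$ in $(0,1)$; see \cite{CET,HH,INSZode}. For $n=2$, Brezis \cite{Brezis} asked whether $U_\varepsilon$ is the only solution of \eqref{GL} (Open Problem~2.1) and whether it minimizes $E_\varepsilon$ (Open Problem~2.2). Both questions make sense in every dimension. For large $\varepsilon$ the energy is strictly convex and both answers are positive.

The question of minimality is now settled. Stability of $U_\varepsilon$ was proved by Lieb--Loss and Mironescu for $n=2$ \cite{LL,Mir95}, and by Ignat--Nguyen in higher dimensions \cite{IN24}. Ignat--Nguyen--Slastikov--Zarnescu showed that $U_\varepsilon$ is the unique minimizer when $n\geq7$ \cite{INSZ}. Chen--Liu--Wei--Yang proved this for $n=2$ by a comparison with the entire vortex \cite{CLWY}, and Ignat--Nguyen extended that comparison to all $n\geq2$ \cite{IN26}.

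Those arguments bound the energy from below, so they do not exclude critical points of higher energy. In the disk, such points were excluded by Pacard--Rivi\`ere for small $\varepsilon$ \cite{PR}, and Ji--Sheng gave another partial answer \cite{JS}. Deng--Li--Liu--Ma \cite{DLLM} then solved Open Problem~2.1 for all $\varepsilon$. (We know their theorem from the account in \cite[Section~1]{CLWY24}. We have not seen its proof and do not use it.) For $n\geq3$ we are not aware of a uniqueness theorem for \eqref{GL} outside the range where the energy is convex.

Our main result gives uniqueness in all the remaining dimensions. No minimality, stability, symmetry or energy bound is assumed.

\begin{theorem}\label{main}
Let $n\geq3$ and $\varepsilon>0$. If $u\in H^1\cap L^4(B_1;\R^n)$ is a weak solution of \eqref{GL}, then $u=U_\varepsilon$.
\end{theorem}

Together with \cite{DLLM}, this shows that $U_\varepsilon$ is the only critical point of $E_\varepsilon$ with boundary value $x$, for every $n\geq2$ and every $\varepsilon>0$. Since a minimizer exists, Theorem~\ref{main} also contains the case $n\geq3$ of \cite[Theorem~1.1]{IN26}. The proof does not use the entire vortex. It does not cover $n=2$.

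We now describe the argument. The starting point is Mironescu's idea \cite{Mir96} of dividing a solution by a radial profile centered at one of its zeros and applying a Pohozaev identity to the quotient. It was carried to entire solutions in higher dimensions by Millot--Pisante and Pisante \cite{MP,Pis}. For $n\geq7$ we may center the identity at the origin and conclude by Hardy's inequality, in the spirit of \cite{INSZ}.

For $3\leq n\leq6$ we center it at a zero $a$. If $a\neq0$, the boundary is not a sphere about $a$. Its eccentricity, combined with the conservation law for translations, contributes a positive term of order $|a|^2$. A contradiction follows if all errors are smaller than this term. When $|a|^2\geq1/6$, an explicit algebraic profile is accurate enough.

When $a$ is small, the errors must be $O(|a|^2)$ with a small constant. The obstacle is the boundary layer of $U_\varepsilon$, which is not centered at $a$. We follow the layer by using a different profile on each ray from $a$, namely the one that reaches the value $1$ where the ray leaves the ball. The resulting errors involve two derivatives of the profile with respect to the radius of the ball. They are controlled by a convexity property in the variable $r^3$.

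Section~\ref{sec:ode} contains the estimates for the profiles, and Section~\ref{sec:poh} the Pohozaev identity and the boundary computations. The two ranges of $|a|$ are treated in Sections~\ref{sec:far} and~\ref{sec:near}. All numerical constants come from explicit one-variable computations, and decimals are rounded in the safe direction.

\section{Radial profiles and their dependence on the radius}\label{sec:ode}

In this section we estimate the profiles and their first two derivatives with respect to the radius. The estimates are uniform in the radius and are collected in Proposition~\ref{prop:k}. Throughout the paper $n\geq3$, $r=e^t$, and a dot denotes $\partial_t$.

For $T\in\R$, let $P=P(t,T)$, $t\leq T$, be the solution of \eqref{ODE} with $\varepsilon=e^{-T}$, rescaled to the ball of radius $e^T$. Thus
\begin{equation}\label{P}
 \ddot P+(n-2)\dot P-(n-1)P+r^2(1-P^2)P=0,\qquad P(T,T)=1 .
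\end{equation}
We call a function \emph{regular} if it is a smooth function of $r^2$ up to $r=0$. For regular $\phi$ we write $\phi_0$ for its value at $r=0$, and $[\phi]=\phi-\phi_0$. The quotient $P/r$ is a positive radial solution of $\Delta\phi+(1-r^2\phi^2)\phi=0$ in dimension $n+2$. It is therefore regular, and it depends smoothly on its initial value. Put
\[
 \chi=\dot P/P,\qquad m=n-2+2\chi,\qquad g=r^2P^2,\qquad G=r^2(1-P^2).
\]
Then $\chi_0=1$, $g+G=r^2$, and
\begin{equation}\label{chi}
 \dot\chi=(1-\chi)(n-1+\chi)-G,\qquad \dot g=2(1+\chi)g .
\end{equation}

For the entire vortex, the inequality $\chi\geq1-P^2$ in the next lemma is due to \cite{CLWY} when $n=2$ and to \cite{IN26} in general. We need it on balls.

\begin{lemma}\label{lem:basic}
For $t\leq T$,
\[
 0<\chi<1,\qquad \chi\geq1-P^2,\qquad G\leq(n+2)P^2,\qquad r^2\chi\geq(n-1)(1-\chi).
\]
\end{lemma}

\begin{proof}
We know that $\chi>0$ for $t<T$. If $\chi(T)=0$, then $\ddot P(T)=n-1>0$, which contradicts $P<1$. The identity $\partial_t(r^{n-1}P(1-\chi))=r^{n-1}PG$ gives $\chi<1$.

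Let $D=\chi-1+P^2$, $C=G/P^2$ and $E=n+2-3P^2-C$. By \eqref{chi},
\[
 \dot C=-2r^2P^{-2}D,\qquad \dot D+(n-1+\chi-3P^2)D=P^2E .
\]
Let $\varpi\sim r^n$ be a positive integrating factor, so that $\partial_t(\varpi D)=\varpi P^2E$. Suppose that $D<0$ on some maximal interval. Since $D(T)>0$, the function $\varpi D$ vanishes at both ends. Hence $E$ is negative at some point of the interval and positive at a later one. But $C$ and $P$ increase there, so $E$ decreases. This contradiction proves $D\geq0$. In particular $E_0\geq0$ and $C$ is nonincreasing, so $C\leq C_0\leq n+2$.

Finally let $F=r^2\chi-(n-1)(1-\chi)$. Since $G\leq r^2\chi$, \eqref{chi} gives $\dot\chi\geq-F$. Hence $\dot F+(r^2+n-1)F\geq0$. As $F_0=0$, we get $F\geq0$.
\end{proof}

The next lemma is the source of all decay estimates along rays.

\begin{lemma}\label{lem:rate}
Let $\phi$ and $S\geq0$ be regular, with $\ddot\phi+m\dot\phi=gS$. Then $\dot\phi\geq0$. If moreover $\dot S\geq2\dot\phi$, then
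\[
 (m+3)\dot\phi\leq gS,\qquad\text{that is,}\qquad \ddot\phi\geq3\dot\phi .
\]
In this case $\phi$ is a convex function of $r^3$, and $[\phi]\leq\dot\phi/3$.
\end{lemma}

\begin{proof}
The first claim follows from $\partial_t(r^{n-2}P^2\dot\phi)=r^{n-2}P^2gS$. For $E=gS-(m+3)\dot\phi$, we compute from \eqref{chi} that $\dot E+(n-1)E\geq W\dot\phi$, where
\[
 W=2r^2-2(1-\chi)(n-1+\chi)-(n+1+2\chi)(1-2\chi).
\]
The last inequality of Lemma~\ref{lem:basic} gives
\[
 \chi W\geq(n-1)(2-5\chi+4\chi^2)-(2\chi-6\chi^3)\geq\tfrac78-\tfrac49>0 .
\]
Since $E_0=0$, it follows that $E\geq0$.
\end{proof}

We next vary the radius. Let $L\phi=\ddot\phi+m\dot\phi-2g\phi$. The derivative of $\log P$ with respect to the initial slope is a regular solution of $L\phi=0$ with $\phi_0>0$, so it is positive and increasing. By the implicit function theorem, $P$ is smooth in $T$. Define
\[
 \lambda=-\frac{\partial_TP}{P},\qquad \psi=\frac{\partial_T^2P}{P},\qquad
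 b(T)=\chi(T,T),\qquad \Phi=-b'(T),\qquad v=\psi(T,T).
\]
Differentiating \eqref{P} gives $L\lambda=0$ and $L\psi=6g\lambda^2$. Differentiating the relations $P(T,T)=1$ and $\dot P(T,T)=b(T)$ gives $\lambda(T)=b$ and
\begin{equation}\label{bdry}
 \begin{gathered}
 \dot\lambda(T)=(1-b)(n-1+b)+\Phi,\\
 v=n-1-(n-2)b+2\Phi=\dot\lambda(T)+\Phi+b^2 .
 \end{gathered}
\end{equation}
Thus $\lambda$ is positive and increasing in $t$, and $\lambda\leq b<1$. The Wronskian identity
$\partial_t\bigl(r^{n-2}P^2\lambda^2\partial_t(\phi/\lambda)\bigr)=r^{n-2}P^2\lambda L\phi$ gives a comparison principle for regular $\phi$:
\begin{equation}\label{W}
 L\phi\geq0\quad\Longrightarrow\quad \phi/\lambda\ \text{is nondecreasing in }t.
\end{equation}

\begin{lemma}\label{lem:b}
We have
\begin{gather}
 0\leq\Phi\leq\min\Bigl\{\frac{2(n+2)}{n-1}\,b,\ 3(1-b)\Bigr\},\label{Phi}\\
 \lambda_0\geq b-\frac{n+3}3(1-b),\qquad 0<\psi\leq v .\label{lam0}
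\end{gather}
\end{lemma}

\begin{proof}
From \eqref{chi} we find $L\chi=-2G$ and $L(1-P^2)=-2P^2(n-1+3\chi^2)$. The functions $\chi-\lambda$ and $1-P^2$ vanish at $t=T$. Hence \eqref{W} and the bound $G\leq(n+2)P^2$ give
\[
 0\leq\chi-\lambda\leq\frac{n+2}{n-1}(1-P^2).
\]
Comparing derivatives at $t=T$ yields $0\leq\Phi\leq\frac{2(n+2)}{n-1}b$.

Let $\kappa=\dot\lambda/\lambda\geq0$, $\phi=\kappa\chi-\dot\chi$, $s=1-\chi$ and $E=\phi-3s$. Then $\phi(T)=\Phi$ and $\dot\phi=2G-(m+\kappa)\phi$, so
\[
 \dot E+(m+\kappa)E=-G+3s(s-\kappa).
\]
The right side is nonpositive wherever $E>0$. This is clear if $\kappa\geq s$. If $\kappa<s$, then $G=(n-1+\chi)s+\phi-\kappa\chi>(n+2)s$. Since $E_0=0$, we conclude that $E\leq0$, and \eqref{Phi} follows.

Lemma~\ref{lem:rate} with $S=2\lambda$ gives $3(b-\lambda_0)\leq\dot\lambda(T)\leq(n+3)(1-b)$. Next, $L(\psi-3\lambda^2)=-6\dot\lambda^2\leq0$. By \eqref{W} and \eqref{bdry},
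\[
 \psi/\lambda\geq v/b-3(b-\lambda)\geq v/b-\dot\lambda(T)>0 .
\]
Finally $L\psi\geq0$, so $\psi$ is nondecreasing and $\psi\leq v$.
\end{proof}

We now compare two profiles, as in \cite{CLWY,IN26}, through their quotient. Fix $T_*$ and put $p=P(\cdot,T_*)$. Let $\chi_*,m_*,g_*$ be the quantities associated with $p$. For $t\leq T\leq T_*$ define
\[
 k=\frac Pp\geq1,\qquad \mu=k^2,\qquad \nu=\mu\lambda,\qquad
 \xi=\mu(T,T)=p(T)^{-2},\qquad d=1-\frac{\mu_0}\xi .
\]

\begin{proposition}\label{prop:k}
Let $3\leq n\leq6$ and $b_n=\frac{n+3}{n+6}$. For $t\leq T\leq T_*$:
\begin{enumerate}
\item[(i)] $0\leq d\leq\frac25b$ and $\chi\geq\chi_*\geq d$;
\item[(ii)] $\lambda_0\mu_0\geq\mu_0-1$;
\item[(iii)] $0\leq[\mu]\leq\min\{1,2(T_*-T)\}\,[\nu]$;
\item[(iv)] $0<[\nu]\leq b_n\sqrt\xi\,k\,e^{3(t-T)}\leq b_n\xi e^{3(t-T)}$;
\item[(v)] $\displaystyle\int_{-\infty}^T\frac{(\partial_t(\mu\psi))^2}{4\,\partial_t(\mu g)}\dd t\leq\mu_0K$, where $\displaystyle K=\frac{(1+1.1\,b)v^2+9b^2v}{8(n+1)}$.
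\end{enumerate}
\end{proposition}

\begin{proof}
The functions $k$, $k_1=-\partial_Tk=k\lambda$ and $k_2=\partial_T^2k=k\psi$ are positive. They solve $\ddot\phi+m_*\dot\phi=g_*S$ with, respectively,
\[
 S=k^3-k,\qquad S=(3k^2-1)k_1,\qquad S=(3k^2-1)k_2+6kk_1^2 .
\]
Lemma~\ref{lem:rate}, for the profile $p$, applies to them in this order. So all three are nondecreasing and convex in $r^3$, and so is $\mu$.

(i) We have $\chi-\chi_*=\dot k/k\geq0$. By Lemma~\ref{lem:basic},
\begin{equation}\label{chistar}
 \chi_*\geq1-p^2\geq\max\{1-1/\mu,\ 1-1/\xi\}\geq d .
\end{equation}
Convexity gives $\xi d\leq\dot\mu(T)/3$, that is, $d\leq\frac23(b-\chi_*(T))\leq\frac23(b-d)$.

(ii) The same inequality gives $\mu_0/\xi\geq\chi_*(T)/b\geq(1-1/\xi)/b$, so $\xi-1\leq b\mu_0$. Since $L(\mu-1)=6\dot k^2\geq0$, \eqref{W} yields $(\mu_0-1)/\lambda_0\leq(\xi-1)/b\leq\mu_0$.

(iii) Let $\phi=\lambda-1+1/\mu$. Then $\phi_0\geq0$ by (ii), and $L\phi=2(g-g_*)(1-1/\mu)+2\dot k^2/\mu^2\geq0$. By \eqref{W}, $\phi$ is nonnegative and nondecreasing. Hence $\mu\phi=\nu-\mu+1$ is nondecreasing, and $[\mu]\leq[\nu]$. Moreover $\partial_T[\mu]=-2[\nu]$ and $\partial_T[\nu]=-[k_1^2+kk_2]\leq0$. As $[\mu]=0$ when $T=T_*$, integration in $T$ gives $[\mu]\leq2(T_*-T)[\nu]$.

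(iv) We have $[\nu]/k=[k_1]+k_0\lambda_0[k]/k\leq[k_1]+\lambda_0[k]$. The right side is convex in $r^3$ and vanishes at $r=0$. Its value at $t=T$ is
\[
 \sqrt\xi\,\bigl(b-(2\sqrt{1-d}-1)\lambda_0\bigr)\leq\sqrt\xi\,(b-\lambda_0/2).
\]
By \eqref{lam0}, $\lambda_0\geq\max\{0,\frac{n+6}3(b-b_n)\}$. Hence $b-\lambda_0/2\leq b_n$.

(v) Lemma~\ref{lem:rate} bounds $\dot k$ and $\dot k_2$, and gives
\[
 0\leq\partial_t(\mu\psi)=k\dot k_2+\dot kk_2
 \leq\frac{2\mu^2g_*}{m_*+3}\bigl((2-1/\mu)\psi+3\lambda^2\bigr).
\]
Also $\partial_t(\mu g)=\partial_t(\mu^2g_*)\geq2(1+\chi_*)\mu^2g_*$. By \eqref{chistar}, the quotient of these two derivatives is at most $(\psi+3b^2)/(n+1+2d)$. Since
\[
 \int\psi\,\partial_t(\mu\psi)\dd t=\frac12\int\bigl(\partial_t(\mu\psi^2)+\dot\mu\psi^2\bigr)\dd t\leq\frac12\xi(1+d)v^2,
\]
the integral in (v) is at most
\[
 \mu_0\,\frac{(1+d)v^2+6b^2v}{8(n+1+2d)(1-d)} .
\]
For $n\leq6$ and $d\leq\frac25b$ we have $(n+1+2d)(1-d)\geq(n+1)(1-b/3)$. It remains to note that $(1+\frac25b)/(1-b/3)\leq1+1.1\,b$ and $1/(1-b/3)\leq\frac32$.
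\end{proof}

\section{The Pohozaev identity and the boundary terms}\label{sec:poh}

In this section we derive a Pohozaev identity with an arbitrary center and use it to settle the case $n\geq7$. We then compute the positive boundary contribution produced by a center other than the origin.

Let $u$ be as in Theorem~\ref{main}. Testing the equation with $(u\cdot e-1)_+\,e$, for unit vectors $e$, shows that $|u|\leq1$. Hence $u$ is smooth up to the boundary. We rescale to $B_R$ with $R=1/\varepsilon$, so that from now on
\[
 -\Delta u=(1-|u|^2)u\quad\text{in }B_R,\qquad u=x/R\quad\text{on }\partial B_R .
\]

Fix $a\in B_R$ and write $x=a+e^t\theta$ with $\theta\in\mathbb S^{n-1}$. The ball becomes $\{t<T(\theta)\}$. From here on $\nabla$, $\dv$ and $\Delta$ act in $\theta$, and the equation reads
\[
 \ddot u+(n-2)\dot u+\Delta u+r^2(1-|u|^2)u=0 .
\]
We write $\av{\cdot}$ for the mean over $\theta$, and
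\[
 \iint F=\av{\int_{-\infty}^{T(\theta)}F\dd t},\qquad Q[w]=|\nabla w|^2-(n-1)|w|^2 .
\]
Note that $\av{Q[w]}=0$ when $w$ is linear in $\theta$.

Let $\Pi(t,\theta)$ and $\mu(t,\theta)$ be smooth positive functions such that $\mu/\Pi^2$ does not depend on $\theta$. Put $w=u/\Pi$, $\sigma=1-|w|^2$, $m=n-2+2\dot\Pi/\Pi$ and $g=r^2\Pi^2$. Define $V$ by
\[
 \ddot\Pi+(n-2)\dot\Pi+\Delta\Pi+r^2(1-\Pi^2)\Pi=(n-1+V)\Pi,
\]
and set
\begin{align*}
 H&=\mu\bigl(\tfrac12|\dot w|^2-\tfrac12Q[w]-\tfrac14g\sigma^2\bigr),\\
 I&=\bigl(m\mu-\tfrac12\dot\mu\bigr)|\dot w|^2+\tfrac12\dot\mu\,Q[w]
   +\tfrac14\partial_t(\mu g)\,\sigma^2+\mu V\,w\cdot\dot w .
\end{align*}

\begin{lemma}\label{lem:poh}
Let $\bar w(\theta)=w(T(\theta),\theta)$. If $I$ is integrable, then
\begin{equation}\label{poh}
 \av{\mu\Bigl(\tfrac12(1+|\nabla T|^2)|\dot w|^2-\tfrac12Q[\bar w]-\tfrac14g\sigma^2\Bigr)\Big|_{t=T}}
 +\iint I=\lim_{t\to-\infty}\av H .
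\end{equation}
\end{lemma}

\begin{proof}
The quotient solves
\[
 \ddot w+m\dot w+\mu^{-1}\dv(\mu\nabla w)+(n-1+V)w+g\sigma w=0 .
\]
Multiplying by $\mu\dot w$ gives $\dot H+\dv(\mu\nabla w\cdot\dot w)+I=0$. We integrate over $\{t_0<t<T(\theta)\}$ and let $t_0\to-\infty$. The flux through $t=T$ is $H-\mu\nabla T\cdot\nabla w\cdot\dot w$. It takes the stated form because $\nabla\bar w=\nabla w+\dot w\,\nabla T$.
\end{proof}

Two cases follow at once.

\begin{proposition}\label{prop:easy}
If $u(0)=0$, or if $n\geq7$, then $u$ is the radial vortex.
\end{proposition}

\begin{proof}
Take $a=0$, $T=\log R$ and $\Pi=P(\cdot,T)$. Then $V=0$ and $\bar w=\theta$, so the first term in \eqref{poh} is nonnegative. It suffices to prove that $\dot w=0$.

If $u(0)=0$, take $\mu=1$. As $t\to-\infty$, $w$ tends to a linear function of $\theta$ and $\av H\to0$. Hence $\iint m|\dot w|^2\leq0$.

If $n\geq7$, take $\mu=r^{n-2}$. Since $w$, $\dot w$ and $\nabla w$ are $O(1/r)$, both $H$ and $I$ are $O(r^{n-4})$. Therefore
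\[
 \frac{n-2}2\iint r^{n-2}\bigl(|\dot w|^2+Q[w]\bigr)+2\iint r^{n-2}\chi|\dot w|^2\leq0 .
\]
Poincar\'e's inequality on the sphere gives $\av{Q[w]}\geq-(n-1)|\av w|^2$, and $\av w=0$ at $t=T$. By Hardy's inequality and $(n-2)^2/4\geq n-1$, the first integral is nonnegative. Hence $\dot w=0$.
\end{proof}

We now assume $a\neq0$ and describe the boundary as seen from $a$. Put $\delta=|a|/R$ and $e=a/|a|$. The ray with direction $\theta$ meets $\partial B_R$ at $R\omega$, where
\[
 \omega=\delta e+\rho\,\theta,\qquad T=\log(R\rho),\qquad 1-\delta\leq\rho\leq1+\delta .
\]
The boundary value of $u$ on this ray is $\omega$. Let $\vartheta$ be the angle between $e$ and $\theta$, and $\gamma$ the angle between $\theta$ and $\omega$. Then $\sin\gamma=\delta\sin\vartheta$ and $\rho=\cos\gamma-\delta\cos\vartheta$. Set
\[
 y=\frac{\delta\cos\vartheta}{\cos\gamma}\in[-\delta,\delta],\qquad j=1-y,\qquad
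 \tau=\tan^2\gamma,\qquad T_*=\log(R+|a|).
\]
We have $\rho=j\cos\gamma$ and $(1-y^2)\cos^2\gamma=1-\delta^2$, whence
\begin{equation}\label{geo1}
 \tau=\frac{\delta^2-y^2}{1-\delta^2},\qquad T_*-T=\artanh\delta+\artanh y .
\end{equation}
Since $\partial_\vartheta\gamma=y$, we find $\partial_\vartheta T=\tan\gamma$. Thus
\begin{equation}\label{geo2}
 \begin{gathered}
 |\nabla T|^2=\tau,\qquad \Delta T=(n-1+\tau)y,\\
 A:=-Q[\omega]=(n-1)(1-\rho^2)-\rho^2\tau=(n-1)y(2-y)+(n-2)\rho^2\tau .
 \end{gathered}
\end{equation}
The unit vector $\mathbf n=\sin\gamma\,\theta+\cos\gamma\,\partial_\vartheta\theta$ is orthogonal to $\omega$. From $\Delta\omega+(n-1)\omega=(n-1)\delta e+(\Delta\rho)\theta+2\nabla\rho$ we obtain
\begin{equation}\label{geo3}
 \begin{gathered}
 \nabla T\cdot\nabla\omega=j\tan\gamma\;\mathbf n,\\
 \Delta\omega+(n-1)\omega=A\omega+j\tan\gamma\,\bigl(1+y-(n-2)j\cos^2\gamma\bigr)\mathbf n .
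 \end{gathered}
\end{equation}

The map $\theta\mapsto-\theta$ fixes $\gamma$ and changes the sign of $y$. Using also $1/\rho=(\cos\gamma+\delta\cos\vartheta)/(1-\delta^2)$, we get
\begin{equation}\label{means}
 \begin{gathered}
 \av{\sin^2\gamma}=\frac{n-1}n\delta^2,\qquad \av{\sin^4\gamma}=\frac{n^2-1}{n(n+2)}\delta^4,\\
 \av{\rho^2}=(1-\delta^2)^2\av{\rho^{-2}}=1-\frac{n-2}n\delta^2 .
 \end{gathered}
\end{equation}
Finally let $\Gamma$ be a smooth function of $T$. We have $\mathrm dy/\mathrm dT=-(1-y^2)$. Integrating the divergences of $y\Gamma\nabla T$ and $(2-y)\Gamma\nabla T$ gives
\begin{align}
 \av{\Gamma\,y\Delta T}&=\av{\tau\bigl((1-y^2)\Gamma-y\Gamma'\bigr)},\label{ibp1}\\
 \av{\Gamma A}&=\av{\tau\bigl(((n-2)\rho^2-1-2y+2y^2)\Gamma-(2-y)\Gamma'\bigr)}.\label{ibp2}
\end{align}

The boundary term of \eqref{poh} will contain $\frac12\av A$ and an expression of the form
\[
 \Tc[h]=\tfrac12\av{(1+\tau)\,|\dot u-h(T)u|^2\big|_{t=T}}.
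\]
For $n=3$ the mean of $A$ is negative. The next lemma shows that translation invariance makes the sum positive. Define
\begin{align*}
 \Gc_3(\delta)&=\delta^2\Bigl(\frac13-\frac{3\delta^2}{5(4-\delta^2)}\Bigr),\\
 \Gc_n(\delta)&=\frac{n-1}{2n}\delta^2\bigl(n-3-\delta^2+(1+\delta)^{2-n}\bigr)\qquad(n\geq4).
\end{align*}

\begin{lemma}\label{lem:gain}
Let $h\geq0$ be smooth and nonincreasing. Then $\Tc[h]+\frac12\av A\geq\Gc_n(\delta)$. For $n=3$ we have more precisely
\begin{equation}\label{gain3}
 \Tc[h]+\tfrac12\av A\geq\Gc_3(\delta)+\frac1{2+\delta}\av{\rho^2\tau\cos\gamma\;h\,|h'|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\av{\cdot}_\omega$ be the mean over $\omega\in\mathbb S^{n-1}$, and put $\zeta=e\cdot\omega$ and $e^\top=e-\zeta\omega$. Then
\[
 \rho\cos\gamma=1-\delta\zeta,\qquad \rho^2=1+\delta^2-2\delta\zeta,\qquad
 \delta|e^\top|=\rho\sin\gamma,\qquad \mathrm d\omega=\frac{\rho^{n-1}}{\cos\gamma}\,\mathrm d\theta .
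\]
In particular $h$ is nondecreasing in $\zeta$. Let $\Psi$ be $R$ times the outer normal derivative of $u$ on $\partial B_R$. There we have $R\,\partial_eu=\zeta\Psi+e^\top$ and $\dot u=(1-\delta\zeta)\Psi-\delta e^\top$. Multiplying the equation by $\partial_eu$ and integrating over $B_R$ gives
\begin{equation}\label{transl}
 \av{\tfrac12\zeta|\Psi|^2+e^\top\cdot\Psi}_\omega=0 .
\end{equation}
With $\mathbf c=\delta e^\top+h\omega$, we can write
\[
 \Tc[h]=\av{\frac{\rho^{2-n}}{2(1-\delta\zeta)}\bigl|(1-\delta\zeta)\Psi-\mathbf c\bigr|^2}_\omega .
\]

Let $n\geq4$. We use $\rho\leq1+\delta$ and add $\delta$ times \eqref{transl}. This gives
\[
 (1+\delta)^{n-2}\Tc[h]\geq
 \frac12\av{|\Psi-h\omega|^2+\frac{\delta^2|e^\top|^2+h^2\delta\zeta}{1-\delta\zeta}}_\omega
 \geq\frac{n-1}{2n}\delta^2,
\]
because $1/(1-\delta\zeta)\geq1+\delta\zeta$, $\delta\zeta/(1-\delta\zeta)\geq\delta\zeta$ and $\av{h^2\zeta}_\omega\geq0$. Also $\av{\rho^2\tau}=\av{(1+y^2)\sin^2\gamma}\leq(1+\delta^2)\frac{n-1}n\delta^2$. The claim follows from \eqref{geo2} and \eqref{means}.

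Let $n=3$ and $q=2/(2+\delta)$. Put
\[
 N=\cos\gamma+q\delta\zeta=q+(1-q\rho)\cos\gamma\geq q(1-\delta/2)>0 .
\]
We add $q\delta$ times \eqref{transl} to $\Tc[h]$. The coefficient of $|\Psi|^2$ becomes $N/2$, and minimizing pointwise in $\Psi$ gives
\[
 \Tc[h]\geq\av{\frac{\delta^2|e^\top|^2}{2\rho(1-\delta\zeta)}}_\omega
 -\av{\frac{(1-q\rho)^2\sin^2\gamma}{2N}}_\omega
 +\av{\frac{q\delta\zeta h^2}{2\rho(1-\delta\zeta)N}}_\omega .
\]
The first term equals $\frac12\av{\rho^2\tau}$. Its sum with $\frac12\av A$ is $\av{1-\rho^2}=\delta^2/3$.

For the second term, the mean over $\omega$ is $\frac1{2\delta}\int_{1-\delta}^{1+\delta}(\cdot)\,\rho\dd\rho$, and $\rho\sin^2\gamma\leq2\rho(1-\cos\gamma)=\delta^2-(1-\rho)^2$. Its absolute value is therefore at most
\[
 \frac1{4\delta(1-\delta^2/4)}\int_{-\delta}^{\delta}(s+\delta/2)^2(\delta^2-s^2)\dd s
 =\frac{3\delta^4}{5(4-\delta^2)} .
\]

In the third term, $\rho(1-\delta\zeta)N=(1-\delta\zeta)(1-\delta\zeta(1-q\rho))$ and $1-q\rho\geq-\frac13$. This product is at most $1$ for $\zeta\geq0$ and at least $1$ for $\zeta\leq0$. So the third term is at least $\frac12q\delta\av{\zeta h^2}_\omega$. Integrating by parts in $\zeta$, with $\mathrm dT/\mathrm d\zeta=-\delta/\rho^2$, gives
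\[
 \delta\av{\zeta h^2}_\omega=\av{\sin^2\gamma\;h|h'|}_\omega=\av{\rho^2\tau\cos\gamma\;h|h'|}.
\]
This proves \eqref{gain3}.
\end{proof}

\section{Exclusion of zeros away from the center}\label{sec:far}

In this section we apply \eqref{poh} with an explicit radial function $\Pi$. It does not solve the profile equation, so there is an error that does not vanish with $\delta$. We bound the bulk integrand below by an exact derivative, and we show that the error is smaller than $\Gc_n(\delta)$ once $\delta^2\geq1/6$.

\begin{proposition}\label{prop:far}
Let $3\leq n\leq6$. Every zero $a$ of $u$ satisfies $|a|^2<R^2/6$.
\end{proposition}

\begin{proof}
Suppose that $u(a)=0$ and $\delta^2\geq1/6$. Let $c=n+1$ and take $\mu=1$, $\Pi^2=r^2/(r^2+c)$. In this proof only, we write $\chi=\dot\Pi/\Pi=c/(r^2+c)$ and $z=1-\chi=\Pi^2$. Then
\[
 \dot\chi=-2\chi z,\qquad m=n-2+2\chi,\qquad g=cz^2/\chi,\qquad V=z(2-3\chi).
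\]

\emph{Step 1: the bulk term.} Define
\begin{align*}
 \ell(s)&=\frac{s^2(7+21s-30s^2)^2}{16(1+2s)(1+2s+4s^2)}+\frac{s(3-5s)^2}{8(1+2s)},\\
 \Xi&=\frac c4z^2\sigma^2-\frac12z^2\Bigl(2-\frac52\chi\Bigr)\sigma-\frac1c\int_\chi^1\ell(s)\dd s .
\end{align*}
We claim that $I\geq\dot\Xi$. With $M=1+2\chi$, $\alpha=\frac12\chi(3-5\chi)$ and $X=cz\sigma$, differentiation gives
\[
 I-\dot\Xi=m|\dot w|^2+z(\alpha+X)\,w\cdot\dot w
 +\frac zc\Bigl(\frac M{2\chi}X^2+\frac{\chi(13-15\chi)}2X+2\chi\ell(\chi)\Bigr).
\]
We have $|w|^2\leq1/z$ since $|u|\leq1$, and $4m\geq cM$ since $n\geq3$. So the first two terms add up to at least $-z(\alpha+X)^2/(cM)$. Hence
\[
 \frac cz(I-\dot\Xi)\geq\frac{1+2\chi+4\chi^2}{2\chi M}X^2
 +\frac{\chi(7+21\chi-30\chi^2)}{2M}X-\frac{\alpha^2}M+2\chi\ell(\chi).
\]
By the choice of $\ell$, the minimum of the right side over $X$ is zero. This proves the claim.

For $s\geq0$,
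\[
 (1+2s)(1+2s+4s^2)-\tfrac{52}5s=\bigl(1-\tfrac{69}{10}s+12s^2\bigr)+\tfrac s2(4s-1)^2>0 .
\]
Since $\int_0^1s(7+21s-30s^2)^2\dd s=\frac{103}4$, it follows that
\[
 \int_0^1\ell\dd s\leq\frac5{832}\cdot\frac{103}4+\frac18\Bigl(\frac{26}3-\frac{121}{16}\log3\Bigr)<0.1996<\frac15 .
\]

\emph{Step 2: the boundary term.} Since $u(a)=0$, $w$ tends to a linear function of $\theta$ as $t\to-\infty$, and $\av H$ and $\Xi$ tend to zero. At $t=T$ we have $\bar w=\omega/\sqrt z$, $\sigma=-\chi/z$ and $\dot w=(\dot u-\chi u)/\sqrt z$. Also
\[
 -Q[\bar w]=\frac{A-\chi^2\tau}z=A+\frac\chi z(A-\tau)+\chi\tau,\qquad \frac14g\sigma^2=\frac c4\chi .
\]
We insert these values and Step~1 into \eqref{poh}, and use $1/z\geq1$ and Lemma~\ref{lem:gain}. With all functions evaluated at $t=T$, we obtain
\begin{equation}\label{far}
 \Gc_n(\delta)+\frac12\av{\frac\chi z(A-\tau)}+\frac12\av{\chi\tau}
 \leq\frac1{5c}+\av{\chi z\Bigl(\frac{n-3}4+\frac54\chi\Bigr)}.
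\end{equation}

Here $\chi/z=c/(R\rho)^2$. Formula \eqref{ibp2} with $\Gamma=\rho^{-2}$, followed by \eqref{ibp1} with $\Gamma=1$ and \eqref{geo1}, gives
\[
 \av{\rho^{-2}(A-\tau)}=\av{\tau(n+2\tau)}=\frac{\delta^2}{1-\delta^2}\bigl(n-1+\av\tau\bigr).
\]
Using $\av\tau\geq\frac{n-1}n\delta^2$ and \eqref{means}, we deduce
\begin{equation}\label{L1}
 \frac12\av{\frac\chi z(A-\tau)}\geq\frac{n-1}2\,\delta^2(1-\delta^2)\Bigl(1+\frac{n-1}n\delta^2\Bigr)\av{\frac\chi z}.
\end{equation}
Formula \eqref{ibp1} with $\Gamma=\chi$ gives $(n-1)\av{\chi y^2}=\av{\chi\tau(1+2yz-2y^2)}\leq\frac32\av{\chi\tau}$. Since $\delta^2=y^2+(1-\delta^2)\tau$, this implies
\begin{equation}\label{L2}
 \frac12\av{\chi\tau}\geq\frac{2\delta^2}{7-4\delta^2}\av\chi .
\end{equation}

\emph{Step 3: the comparison.} If $\frac16\leq\delta^2\leq\frac56$, the coefficients in \eqref{L1} and \eqref{L2} are at least $0.077(n-1)$ and $\frac1{19}$. The maximum of $\frac54z^2(1-z)-\frac z{19}$ on $[0,1]$ is less than $0.151$, and $0.173\chi-0.327\chi^2\leq0.023$. Therefore
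\[
 \frac54\chi^2z\leq0.154\frac\chi z+\frac\chi{19},\qquad
 \frac14\chi z\leq0.077\frac\chi z+0.023 .
\]
So \eqref{far} gives $\Gc_n(\delta)\leq\frac1{5c}+0.023(n-3)$.

If $\delta^2\geq\frac56$, the coefficient in \eqref{L2} is at least $\frac5{11}$. Since $\chi z(\frac14+\frac54\chi)\leq\frac9{20}\chi$, \eqref{far} gives $\Gc_n(\delta)\leq\frac1{5c}+\frac1{16}(n-4)_+$.

In both cases
\[
 \Gc_n(\delta)\leq0.05,\ 0.063,\ 0.096,\ 0.154\qquad\text{for }n=3,4,5,6 .
\]
On the other hand, for $\frac16\leq\delta^2<1$,
\[
 \Gc_n(\delta)\geq0.051,\ 0.083,\ 0.122,\ 0.196\qquad\text{for }n=3,4,5,6 .
\]
For $n=3$ this follows from concavity in $\delta^2$. For $n=4$, note that $\delta^2(1-\delta^2)\geq\frac5{36}$ when $\delta^2\leq\frac56$, and that $\delta/(1+\delta)$ is increasing. For $n=5,6$, drop $(1+\delta)^{2-n}$ and use monotonicity. We have reached a contradiction.
\end{proof}

\section{Exclusion of zeros near the center}\label{sec:near}

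In this section we use a different profile on each ray. Lemma~\ref{lem:ray} bounds the errors caused by the dependence on $\theta$. Proposition~\ref{prop:near} then compares them with $\Gc_n(\delta)$.

Assume that $3\leq n\leq6$, $u(a)=0$ and $0<\delta^2\leq\frac16$. Then
\begin{equation}\label{small}
 \begin{gathered}
 |y|\leq0.41,\qquad j^2\geq0.35,\qquad \cos^2\gamma\geq\tfrac56,\qquad 2\artanh\delta<\tfrac78,\\
 \tau\leq\tfrac15,\qquad \tau\leq\tfrac6{25}j^2,\qquad y^2\tau\leq\tfrac1{20}\delta^2 .
 \end{gathered}
\end{equation}
The second bound for $\tau$ follows from $\delta^2j^2-(1-\delta^2)(\delta^2-y^2)=(y-\delta^2)^2$.

We choose
\[
 \Pi(t,\theta)=P(t,T(\theta)),\qquad \mu=\Pi^2/p^2,\qquad p=P(\cdot,T_*),
\]
and use the notation of Section~\ref{sec:ode} on each ray. In particular $b,\Phi,v,\xi,d,\mu_0,\lambda_0$ and $K$ are functions of $T=T(\theta)$. With this choice $\bar w=\omega$ and
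\begin{equation}\label{Y}
 Y:=\mu V=k\Delta k=-\nu\Delta T+\mu\psi\,\tau,\qquad \nabla\mu=-2\nu\nabla T .
\end{equation}

\begin{lemma}\label{lem:id}
We have
\begin{equation}\label{id}
 \Tc[b]+\tfrac12\av{\mu_0A-\mu_0\lambda_0^2\tau}+\mathcal R\leq0,
\end{equation}
where
\[
 \mathcal R=\iint\Bigl(\mu(n-2+\chi+\chi_*)|\dot w|^2+\tfrac12\dot\mu\,(Q[w]+A)
 +\tfrac14\partial_t(\mu g)\sigma^2+\tfrac12\dot Y\sigma\Bigr).
\]
\end{lemma}

\begin{proof}
Since $u(a)=0$, we have $w=w_0+O(r)$ together with first derivatives, where $k_0w_0$ is linear in $\theta$. So $I$ is integrable. Integration by parts on the sphere gives
\[
 \lim_{t\to-\infty}\av H=-\tfrac12\av{\mu_0Q[w_0]}=-\tfrac12\av{Q[k_0w_0]+Y_0|w_0|^2}=-\tfrac12\av{Y_0|w_0|^2}.
\]
As $\sigma=0$ at $t=T$, we also have
\[
 \iint Yw\cdot\dot w=\tfrac12\av{Y_0(1-|w_0|^2)}+\tfrac12\iint\dot Y\sigma .
\]
The terms containing $w_0$ cancel in \eqref{poh}, and $\av{Y_0}=-\av{|\nabla k_0|^2}=-\av{\mu_0\lambda_0^2\tau}$. The boundary term of \eqref{poh} is at least $\Tc[b]+\frac12\av{\xi A}$, because $\xi\geq1$. Finally $\iint\dot\mu A=\av{(\xi-\mu_0)A}$ and $m\mu-\frac12\dot\mu=\mu(n-2+\chi+\chi_*)$.
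\end{proof}

The remainder is estimated ray by ray. We use the term in $\sigma^2$ to absorb the part containing $\psi$, and the term in $|\dot w|^2$ to absorb the rest.

\begin{lemma}\label{lem:ray}
Let $\beta=0.085$, and let $\alpha_n=0.126,\ 0.196,\ 0.28,\ 0.37$ for $n=3,4,5,6$. Then
\[
 \mathcal R\geq-\av{\mu_0\bigl(\beta\,y\Delta T+\alpha_nj^2\tau+K\tau^2\bigr)} .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:k}(v), on each ray
\begin{equation}\label{Kterm}
 \int\Bigl(\tfrac14\partial_t(\mu g)\sigma^2+\tfrac12\tau\,\partial_t(\mu\psi)\,\sigma\Bigr)\dd t\geq-\mu_0K\tau^2 .
\end{equation}
Write $w=\omega+\eta$, so that $\eta=0$ at $t=T$ and $\dot\eta=\dot w$. Then $\sigma=-2\omega\cdot\eta-|\eta|^2$ and
\[
 Q[w]+A\geq2\nabla\omega:\nabla\eta-2(n-1)\omega\cdot\eta-(n-1)|\eta|^2 .
\]
We integrate by parts, first in $\theta$ and then in $t$. There are no boundary terms, and we obtain
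\begin{equation}\label{ZZ}
 \iint\Bigl(\tfrac12\dot\mu(Q[w]+A)-\tfrac12\dot\nu\,\Delta T\,\sigma\Bigr)
 \geq\iint\bigl(\mathbf Z\cdot\dot\eta+J\,\eta\cdot\dot\eta\bigr),
\end{equation}
where
\[
 \mathbf Z=\dv([\mu]\nabla\omega)+J\omega,\qquad J=(n-1)[\mu]-[\nu]\Delta T .
\]

Put $\varrho=[\mu]/[\nu]$. By Proposition~\ref{prop:k}(iii), \eqref{geo1} and \eqref{small},
\begin{equation}\label{rho}
 0\leq\varrho\leq1,\qquad \varrho\leq\tfrac78-2|y|\quad\text{if }y\leq0 .
\end{equation}
In particular $\varrho j\leq1$, $\varrho(2-y)\leq2$ and $-2y\varrho\leq\frac15$. It also follows that $|J|\leq(n-1)[\nu]$. By \eqref{geo3} and \eqref{Y},
\[
 \frac{\mathbf Z}{[\nu]}=(\varrho A-\Delta T)\,\omega
 -j\tan\gamma\,\Bigl(2+\varrho\bigl((n-2)j\cos^2\gamma-1-y\bigr)\Bigr)\mathbf n .
\]
The last bracket is positive and at most $2+(n-3)\varrho j-2y\varrho\leq n-\frac45$.

For the first component we use the second formula for $A$ in \eqref{geo2}. The term $\varrho(n-1)y(2-y)$ has the sign of $\Delta T$, and its modulus is at most $2|\Delta T|$. Hence
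\[
 |\varrho A-\Delta T|\leq|\Delta T|+(n-2)j\sin^2\gamma .
\]
We have $(\Delta T)^2\leq(n-\frac45)y\Delta T$ and $\sin^4\gamma=\tau\sin^2\gamma\cos^2\gamma\leq\frac5{36}\tau$. With $(s_1+s_2)^2\leq\frac32s_1^2+3s_2^2$, we conclude that $|\mathbf Z|\leq[\nu]\mathcal Z$, where
\[
 \mathcal Z^2=\tfrac32\bigl(n-\tfrac45\bigr)y\Delta T
 +\Bigl(\bigl(n-\tfrac45\bigr)^2+\tfrac5{12}(n-2)^2\Bigr)j^2\tau .
\]

Fix a ray and let $X^2=\int\mu|\dot\eta|^2\dd t$. Since $|\eta(t)|^2\leq(T-t)X^2/\mu_0$, Proposition~\ref{prop:k}(iv) and the Cauchy--Schwarz inequality give
\[
 \int|J\,\eta\cdot\dot\eta|\dd t\leq\frac{(n-1)b_n}6\,\frac\xi{\mu_0}X^2,\qquad
 \int|\mathbf Z\cdot\dot\eta|\dd t\leq b_n\mathcal Z\sqrt{\xi/6}\;X .
\]
For $0\leq d\leq\frac25$ we have $(1-d)(n-2+2d)\geq a_n:=\frac{3n-4}5$. So Proposition~\ref{prop:k}(i) gives $n-2+\chi+\chi_*\geq a_n\xi/\mu_0$. Minimizing over $X$, we find
\[
 \int\Bigl(\mu(n-2+\chi+\chi_*)|\dot\eta|^2+\mathbf Z\cdot\dot\eta+J\eta\cdot\dot\eta\Bigr)\dd t
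 \geq-\frac{\mu_0b_n^2\,\mathcal Z^2}{24a_n-4(n-1)b_n}.
\]
For $n=3,4,5,6$, the number $(24a_n-4(n-1)b_n)/b_n^2$ is at least $42$, $61$, $77$, $92$. Dividing the two coefficients of $\mathcal Z^2$ by these numbers gives at most $\beta$ and $\alpha_n$. Adding \eqref{Kterm} and \eqref{ZZ} completes the proof.
\end{proof}

We can now compare the errors with the boundary gain. The weight $\mu_0$ is split as $1+(\mu_0-1)$. The second part is paid for by the monotonicity of $\mu_0$ in $T$, and the first by Lemma~\ref{lem:gain}.

\begin{proposition}\label{prop:near}
Let $3\leq n\leq6$. Then $u$ has no zero $a$ with $0<|a|^2\leq R^2/6$.
\end{proposition}

\begin{proof}
Suppose that $a$ is such a zero.

\emph{Step 1: bounds for $K$.} By \eqref{bdry} and \eqref{Phi}, $v\leq n+5-(n+4)b$. Hence
\[
 bv\leq\frac{(n+5)^2}{4(n+4)},\qquad b^2v\leq\frac{4(n+5)^3}{27(n+4)^2}.
\]
For $n=3,4,5,6$, the other bound in \eqref{Phi} gives $v\leq2+9b$, $3+6b$, $4+4b$, $5+\frac{12}5b$. Therefore $v\leq\frac{43}8$, $\frac{39}7$, $\frac{76}{13}$, $\frac{191}{31}$. Substitution into the definition of $K$ yields
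\begin{equation}\label{K1}
 K\leq1.8\quad(n=3),\qquad K\leq1.55\quad(n=4,5,6).
\end{equation}
For $n=3$ we need more. In that case $b\geq\Phi/5$, so $v\leq2+\frac95\Phi$, and
\begin{equation}\label{K2}
 K-1.3\,b\Phi\leq\frac{v^2+2.52\,v+14}{32}-0.26\,\Phi^2
 \leq0.72+0.367\,\Phi-0.158\,\Phi^2\leq0.94 .
\end{equation}

\emph{Step 2: the weight $\mu_0-1$.} Let $\Gamma=\mu_0-1\geq0$, so that $\Gamma'=-2\lambda_0\mu_0$. We claim that
\begin{equation}\label{weight}
 \av{\tfrac12\Gamma A-\tfrac12\mu_0\lambda_0^2\tau-\Gamma\bigl(\beta y\Delta T+\alpha_nj^2\tau+K\tau^2\bigr)}\geq0 .
\end{equation}
By \eqref{ibp1} and \eqref{ibp2}, the left side is the mean of $\tau$ times
\begin{multline*}
 \lambda_0\mu_0\Bigl(2-y-\frac{\lambda_0}2-2\beta y\Bigr)\\
 +\Gamma\Bigl(\frac{n-2}2\rho^2-\frac12-y+y^2-\beta(1-y^2)-\alpha_nj^2-K\tau\Bigr).
\end{multline*}
The first bracket is at least $\frac32-y-2\beta y>0$, and $\lambda_0\mu_0\geq\Gamma$ by Proposition~\ref{prop:k}(ii). So this expression is at least $\Gamma$ times
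\[
 j^2+\frac{n-2}2\rho^2-\beta(2-j^2)-\alpha_nj^2-K\tau
 \geq j^2\Bigl(1+\frac5{12}-0.41-0.37-0.44\Bigr)>0,
\]
where we used \eqref{small} and \eqref{K1}. This proves \eqref{weight}.

\emph{Step 3: the weight $1$.} Lemmas~\ref{lem:id} and~\ref{lem:ray}, together with \eqref{weight}, give
\[
 \Tc[b]+\tfrac12\av A\leq\av{\beta y\Delta T+\alpha_nj^2\tau+K\tau^2}.
\]
Since $\Phi\geq0$, Lemma~\ref{lem:gain} applies with $h=b$. When $n=3$, \eqref{small} gives
\[
 \frac{\rho^2\cos\gamma}{2+\delta}=\frac{j^2\cos^3\gamma}{2+\delta}\geq1.3\,\tau,
\]
so the last term of \eqref{gain3} is at least $1.3\av{b\Phi\tau^2}$. Put $K_3=0.94$ and $K_4=K_5=K_6=1.55$. We have $\av{y\Delta T}=\av{(1-y^2)\tau}$ and $\av{j^2\tau}=\av{(1+y^2)\tau}$. Hence \eqref{K1} and \eqref{K2} yield
\[
 \Gc_n(\delta)\leq(\alpha_n+\beta)\av\tau+(\alpha_n-\beta)\av{y^2\tau}+K_n\av{\tau^2}.
\]
Using $\tau\leq\frac65\sin^2\gamma$, \eqref{means} and \eqref{small}, we arrive at
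\begin{equation}\label{final}
 \frac{\Gc_n(\delta)}{\delta^2}\leq(\alpha_n+\beta)\frac{6(n-1)}{5n}+\frac{\alpha_n-\beta}{20}
 +K_n\frac{6(n^2-1)}{25\,n(n+2)} .
\end{equation}
The left side decreases in $\delta$, so it is smallest at $\delta^2=\frac16$. The two sides are bounded as follows:
\[
 \begin{array}{c|cccc}
 n&3&4&5&6\\ \hline
 \text{left side of \eqref{final}, at least}&0.307&0.501&0.733&1.18\\
 \text{right side of \eqref{final}, at most}&0.292&0.491&0.616&0.741
 \end{array}
\]
Thus \eqref{final} fails in each dimension, and no such zero exists.
\end{proof}

\section{Uniqueness}

It remains to combine the preceding propositions.

\begin{proof}[Proof of Theorem~\ref{main}]
Rescale $u$ to $B_R$ as in Section~\ref{sec:poh}. If $n\geq7$, the result is Proposition~\ref{prop:easy}. Let $3\leq n\leq6$. The map $u$ is continuous on $\overline{B_R}$ and equals $x/R$ on the boundary, so it has a zero $a\in B_R$ by Brouwer's theorem. Proposition~\ref{prop:far} gives $|a|^2<R^2/6$, and Proposition~\ref{prop:near} then gives $a=0$. By Proposition~\ref{prop:easy}, $u$ is the radial vortex. Scaling back, $u=U_\varepsilon$.
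\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, Boston, 1994.

\bibitem{Brezis} H. Brezis, Some of my favorite open problems, \emph{Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl.} 34 (2023), 307--335.

\bibitem{CLWY} H.-G. Chen, Y. Liu, J. Wei and W. Yang, On Brezis' open problem 2.2, arXiv:2608.15957.

\bibitem{CLWY24} H.-G. Chen, Y. Liu, J. Wei and W. Yang, On Brezis' open problem 2.4, arXiv:2610.34979.

\bibitem{CET} X. Chen, C. M. Elliott and Q. Tang, Shooting method for vortex solutions of a complex-valued Ginzburg--Landau equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 124 (1994), 1075--1088.

\bibitem{DLLM} Deng, Li, Liu and Ma, solution of Brezis' Open Problem 2.1 (2026), Theorem~1.1, as cited in \cite[Section~1]{CLWY24}.

\bibitem{HH} R.-M. Herv\'e and M. Herv\'e, \'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg--Landau, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994), 427--440.

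\bibitem{IN24} R. Ignat and L. Nguyen, Local minimality of $\R^N$-valued and $\mathbb S^N$-valued Ginzburg--Landau vortex solutions in the unit ball $B^N$, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 41 (2024); arXiv:2111.07669.

\bibitem{IN26} R. Ignat and L. Nguyen, Global minimality of the degree-one Ginzburg--Landau vortex solution in the unit ball in dimensions $n\geq2$, arXiv:2609.35398.

\bibitem{INSZode} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, Uniqueness results for an ODE related to a generalized Ginzburg--Landau model for liquid crystals, \emph{SIAM J. Math. Anal.} 46 (2014), 3390--3425.

\bibitem{INSZ} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, Uniqueness of degree-one Ginzburg--Landau vortex in the unit ball in dimensions $N\geq7$, \emph{C. R. Math. Acad. Sci. Paris} 356 (2018), 922--926.

\bibitem{JS} C. Ji and K. Sheng, A partial answer to Brezis' Open Problem 2.1, arXiv:2608.21896.

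\bibitem{LL} E. H. Lieb and M. Loss, Symmetry of the Ginzburg--Landau minimizer in a disc, \emph{Math. Res. Lett.} 1 (1994), 701--715.

\bibitem{MP} V. Millot and A. Pisante, Symmetry of local minimizers for the three-dimensional Ginzburg--Landau functional, \emph{J. Eur. Math. Soc.} 12 (2010), 1069--1096.

\bibitem{Mir95} P. Mironescu, On the stability of radial solutions of the Ginzburg--Landau equation, \emph{J. Funct. Anal.} 130 (1995), 334--344.

\bibitem{Mir96} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 323 (1996), 593--598.

\bibitem{PR} F. Pacard and T. Rivi\`ere, \emph{Linear and Nonlinear Aspects of Vortices}, Birkh\"auser, Boston, 2000.

\bibitem{Pis} A. Pisante, Two results on the equivariant Ginzburg--Landau vortex in arbitrary dimension, \emph{J. Funct. Anal.} 260 (2011), 892--905.

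\end{thebibliography}

\end{document}
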